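\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bB}{\mathbf B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\liep}{\mathfrak p}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Orb}{Orb}
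\DeclareMathOperator{\dOrb}{\partial Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Archimedean heights of diagonal cycles of arbitrary weight]{Archimedean heights of diagonal cycles of arbitrary weight and derivatives of Jacquet--Rallis orbital integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F70, 14G40; Secondary: 11G18, 22E30}
\keywords{Arithmetic Gan--Gross--Prasad conjecture, Green currents, local systems, relative trace formula, arithmetic transfer}

\begin{abstract}
The relative trace formula approach to the arithmetic Gan--Gross--Prasad conjecture requires a comparison of archimedean heights of diagonal cycles with derivatives of orbital integrals. We prove this comparison for $\U(n)\times\U(n+1)$, for every $n$ and for cycles with coefficients in an algebraic representation of any weight, as an identity without correction term. The Green current and the test function are obtained by applying the same function of the Casimir operator to two explicit measures on compact groups. The derivative vanishes on the orbits of all higher signatures. On compact unitary Shimura varieties we deduce that the archimedean height defined by harmonic Green currents equals, up to sign, the archimedean term of the derivative of the relative trace formula, for a Schwartz test function which depends only on the weight and the level.
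\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The arithmetic Gan--Gross--Prasad conjecture \cite[\S27]{ggp} relates the height of the diagonal cycle on a Shimura variety for $\U(n)\times\U(n+1)$ to the central derivative of a Rankin--Selberg $L$-function. In \cite{zh12}, W.~Zhang proposed to compare the local heights, place by place, with the derivative of the relative trace formula of Jacquet and Rallis \cite{jr}. At an archimedean place the expected comparison is \cite[Conjecture 1.1 (ii)]{rsz}. It asserts, for trivial coefficients, that the local height is given by the derivative for a Gaussian test function up to a correction term, and that the correction term is zero for a suitable Gaussian. For automorphic representations of higher weight one needs the comparison for cycles with coefficients in a local system.

We prove the local comparison in every rank and every weight, without correction term (Theorem \ref{thm:A}). We then derive the identity for archimedean heights on compact Shimura varieties (Theorem \ref{thm:B}).

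\subsection{The local identity}\label{sec:introlocal}

Let $n\geq1$, let $e_0,\dots,e_n$ be the standard basis of $\CC^{n+1}$, and let $\GL_n\subset\GL_{n+1}$ act on $e_1,\dots,e_n$. Put $\bG=\GL_n\times\GL_{n+1}$, with the diagonal subgroup $\bH=\GL_n$. For $0\leq p\leq n$ the hermitian form $\diag(1_{n+1-p},-1_p)$ defines real forms
$$
G_p=\U(n-p,p)\times\U(n+1-p,p)\supset H_p=\U(n-p,p).
$$
On the linear side we have $G'=\bG(\CC)$. A regular element $g\in G'$ matches a regular element $\gamma\in G_p$ for exactly one $p$. For a Schwartz function $f$ on $G'$ we write $\Orb(g,f)$ and $\dOrb(g,f)$ for the value and the derivative at $s=0$ of the Jacquet--Rallis orbital integral, transfer factor included (section \ref{sec:orbits}).

By a \emph{weight} we mean an irreducible algebraic representation $F$ of $\bG$ with a non-zero $\bH$-fixed vector $v$. These are the coefficient systems for which the diagonal cycle is defined, and they correspond to the interlacing pairs of highest weights. We fix a $G_0$-invariant inner product on $F$ with $(v,v)=1$ and put
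$$
\Theta(g)=(g^{-1}v,v)\qquad(g\in\bG).
$$

Let $X=G_1/K$ be the symmetric space of $G_1$, a product of complex balls of dimensions $n-1$ and $n$, and let $Z\subset X$ be the symmetric space of $H_1$. Integration over $Z$, tensored with $v$, is a closed $F$-valued current $\delta_Z$. Let $\Box$ be the Hodge Laplacian on $F$-valued currents and $\Lambda$ the contraction with the K\"ahler form.

Let $\cM$ be the Fr\'echet algebra of entire functions $m(\lambda)$ for which all the norms
$$
|m|_N=\sup_{|\mathrm{Im}\,z|\leq N}(1+|z|)^N|m(z^2)|
$$
are finite. It contains $m_t(\lambda)=e^{-t\lambda}$ for $t>0$. For $m\in\cM$ put
\begin{equation}\label{eq:green}
m^\flat(\lambda)=\frac{m(0)-m(\lambda)}{\lambda},\qquad \cG_m=4\pi\Lambda\, m^\flat(\Box)\,\delta_Z .
\end{equation}
Then $dd^c\cG_m+m(0)\delta_Z=m(\Box)\delta_Z$ is smooth (section \ref{sec:current}), so $\cG_m$ is a Green current for $(Z,v)$ if $m(0)=1$. For regular $\gamma\in G_1$ the cycles $Z$ and $\gamma Z$ are disjoint, and their local height is the period
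$$
\Int_m(\gamma)=\int_{\gamma Z}\langle\cG_m,\gamma v\rangle ,
$$
where $\langle\ ,\ \rangle$ is the $G_1$-invariant hermitian form on $F$ with $\langle v,v\rangle=1$.

The test function attached to $m$ is
$$
f_m=m(D)\mu .
$$
Here $D$ is a normalized Casimir operator of $G'$ (section \ref{sec:casimir}), and $\mu$ is the measure \eqref{eq:mu} on the maximal compact subgroup of $G'$, whose density is an explicit polynomial. The function $f_m$ is a Schwartz function. It has compact support if the Fourier transform of $z\mapsto m(z^2)$ has.

\begin{introtheorem}\label{thm:A}
Let $n\geq1$, let $F$ be any weight, and let $m\in\cM$. Let $g\in G'$ and $\gamma\in G_p$ be regular and matching.
\begin{itemize}
\item[(i)] We have $\Orb(g,f_m)=m(0)\Theta(\gamma)$ if $p=0$, and $\Orb(g,f_m)=0$ if $p\geq1$.
\item[(ii)] If $p=1$, then
$$
\dOrb(g,f_m)=-\Int_m(\gamma).
$$
\item[(iii)] If $p\geq2$, then $\dOrb(g,f_m)=0$.
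\end{itemize}
\end{introtheorem}

For trivial $F$ and $m(0)=1$, part (i) says that $f_m$ is a Gaussian in the sense of \cite[Definition 7.9]{rsz}. Part (iii) is needed in global applications as soon as $n\geq3$, because all orbits with odd $p$ occur in the derivative of the relative trace formula.

\subsection{The global identity}\label{sec:introglobal}

Let $E/E^+$ be a CM extension with $E^+\neq\QQ$. Let $W$ be a hermitian space over $E$ of signature $(n-1,1)$ at one archimedean place $w_0$ and positive definite at the others. We fix a weight $F_w$ at each archimedean place $w$, and a neat level $U$ for the Shimura variety of $\U(W)\times\U(Ee_0\oplus W)$.

For a Hecke function $\varphi$ of level $U$ with regular support at some finite place, let $\hgt_{w_0}(\varphi)$ be the height at $w_0$ of the diagonal cycle against its translate by $\varphi$, computed with the normalized harmonic Green current. Let $\partial J_{w_0}$ be the part of the derivative of the linear relative trace formula in which the factor at $w_0$ is differentiated. Both are defined in section \ref{sec:globaldefs}.

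\begin{introtheorem}\label{thm:B}
There is $m\in\cM$ with $m(0)=1$, depending only on $W$, the weights and $U$, with the following property. Let $\varphi=\otimes\varphi_w$ be as above, and let $f'=\otimes f'_w$, where $f'_w$ is a pure transfer of $\varphi_w$ at the finite places, a Gaussian of weight $F_w$ at the archimedean places $w\neq w_0$, and $f'_{w_0}=f_m$. Then
$$
\hgt_{w_0}(\varphi)=-\partial J_{w_0}(f').
$$
\end{introtheorem}

For trivial weights this is the identity without correction term predicted in \cite[Conjecture 1.1 (ii)]{rsz}, in our normalization and with a Schwartz function at $w_0$. We make no assertion about Gaussians at $w_0$ other than the $f_m$, or about the heights at finite places.

\subsection{The argument}\label{sec:argument}

Let $B=\bigsqcup_pB_p$ be the space of regular orbits, $B_p$ being the part which comes from $G_p$. We do not evaluate either side of Theorem \ref{thm:A} (ii). We show instead that both solve the same evolution equation on $B_1$, in a weak sense which takes the singular orbits into account. There are five steps.

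\smallskip
\noindent(1) \emph{Estimates and uniqueness} (section \ref{sec:estimates}). Orbital integrals are square integrable on $B$, and so are their derivatives on the set where the value vanishes. A continuous bilinear form in $m$ and a test function, for which multiplication by $\lambda$ is adjoint to $D$, is determined by its limit for $m\to1$.

\noindent(2) \emph{Two measures} (section \ref{sec:measures}). The measure $\mu$ has orbital integrals $\Theta\cdot1_{B_0}$. The period $\Int_m$ is the orbital integral of $m^\flat(D)\nu$, for an explicit measure $\nu$ on $K$.

\noindent(3) \emph{The wall} (section \ref{sec:wall}). The group $K=G_0\cap G_1$ maps onto the common boundary of $B_0$ and $B_1$. Suppose that $\Orb(f)$ vanishes on $B_0$. Then $\dOrb(f)$ has a logarithmic singularity at the generic points of this wall, and the coefficient is the boundary value of $\Orb(f)$ from $B_1$.

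\noindent(4) \emph{Green's formula} (section \ref{sec:greenformula}). We lift $\dOrb(f)$ to the compact group $G_0$, where $D$ is elliptic and $D\Theta=0$. The deeper singular orbits have codimension four in $G_0$, so they are removable for square integrable functions. The only boundary term in Green's formula comes from the wall, and it is the measure $\nu$.

\noindent(5) \emph{Reciprocity} (section \ref{sec:proofA}). The operator $D$ is symmetric for the pairing
$$
\int_B\big(\Orb(f_1)\dOrb(f_2)-\dOrb(f_1)\Orb(f_2)\big)\,db .
$$
Take $f_1=f_m$, and let $f_2$ be a transfer of a function on $G_p$. The pairing then converts the unknown derivative of $f_m$ on $B_p$ into the derivative of $f_2$ on $B_0$, to which step (4) applies. A theorem of Xue supplies enough functions $f_2$.

\smallskip
The weight enters steps (4) and (5) only through the equation $D\Theta=0$.

\subsection{Prior work}\label{sec:prior}

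For $n=1$ the archimedean heights are values of the Green functions of Gross and Zagier \cite{gz}, used in higher weight by S.~Zhang \cite{zhs}. In the parallel setting of the arithmetic Siegel--Weil formula, general weights are treated over Shimura curves by Liu \cite{liu}.

The closest result is that of Qiu \cite[Theorem 1.1]{qiu}. For $n=2$ and trivial $F$ he compares periods of Green currents with derivatives of orbital integrals, modulo an orbital integral on $G_1$. In \cite[\S1.4]{qiu} he reports an unverified proposed proof of the analytic part in arbitrary rank, and an announcement by Y.~Luo of a comparison in arbitrary rank. We have seen neither. Cai, Tian and Yin \cite{cty} construct automorphic Green currents from the heat kernel, expand archimedean heights modulo coherent distributions, and reduce the semi-global comparison to a local one. As far as we know, for $n\geq2$ there was no comparison in non-trivial weight, and none on the group without correction term.

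The existence of Schwartz functions as in Theorem \ref{thm:A} (i) is due to Beuzart-Plessis, Liu, Zhang and Zhu \cite[Proposition 4.11]{blzz}. Mihatsch, Sankaran and Yang \cite{msy} construct such functions from Kudla--Millson forms, and theirs are the ones used in \cite{qiu}. The pairing of step (5) is the derivative of the one in the local relative trace formula of \cite{zh14} and \cite[\S6]{xue}. The idea of removing an infinite part of the spectrum by a multiplier, which we use for Theorem \ref{thm:B}, comes from \cite{blzz}.

\section{Setting and the orbital integrals}\label{sec:setting}

\subsection{Groups}\label{sec:groups}

Put $H'=\bH(\CC)$ and $R'=\bG(\RR)$. The group $K'=G_0$ is maximal compact in $G'$, the group $K=G_0\cap G_1$ in $G_1$, and $K_H=K\cap H_1$ in $H_1$. To treat both sides at once we let $(G,L,R)$ denote one of the triples
$$
(G_p,H_p,H_p),\qquad(G',H',R'),
$$
and put $K_G=G\cap G_0$. The Lie algebra of $G_p$ carries the form $\tr(Y_1Y_1')+\tr(Y_2Y_2')$, and that of $G'$ carries four times its real part. These forms define the metrics on $G/K_G$. Let $\|g\|$ be the exponential of the distance from $K_G$ to $gK_G$. It is submultiplicative, invariant under inversion, and bi-invariant under $K_G$. The Schwartz space $\cS(G)$ consists of the smooth functions all of whose left invariant derivatives are $O(\|g\|^{-N})$ for every $N$.

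\subsection{Orbits}\label{sec:orbits}

For $g=(g_1,g_2)\in\bG$ put $\tilde g=g_1^{-1}g_2$. The categorical quotient $\inv\colon\bG\to\bB$ by $\bH\times\bH$ records the invariants of $\tilde g$ under conjugation by $\GL_n$. An element is \emph{regular} if $e_0$ is cyclic for $\tilde g$ and for its transpose. For $g\in G'$ we use instead the invariant $\inv'(g)=\inv(g\bar g^{-1})$, which is that of the matrix
$$
x_g=\tilde g\,\bar{\tilde g}^{-1},
$$
and we call $g$ regular if $g\bar g^{-1}$ is. Elements match if they have the same invariant.

We recall the following from \cite{jr}, \cite[\S2]{zh12}. The smooth variety $\bB$ has a real structure whose set $B$ of regular real points parametrizes the regular $H'\times R'$-orbits in $G'$. It is a disjoint union of open subsets $B_p$, which parametrize the regular $H_p\times H_p$-orbits in $G_p$. All these orbits have trivial stabilizers. The function $\Theta$ is bi-invariant under $\bH$, and we regard it also as a function on $\bB$.

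Let $\Delta(x)=\det(e_0,xe_0,\dots,x^ne_0)$, and put
$$
\omega(g)=i^{n(n+1)/2}\,\overline{\det\tilde g}^{\,n}\,\Delta(x_g),\qquad
\eta(r_1,r_2)=\sgn(\det r_1)^{n+1}\sgn(\det r_2)^n .
$$
The function $\omega$ is real, since $\bar x_g=x_g^{-1}$ and $\Delta(x^{-1})=(-1)^{n(n+1)/2}\det(x)^{-n}\Delta(x)$. Its sign changes by $\eta(r)$ under $g\mapsto h^{-1}gr$. For $f\in\cS(G')$ and $\phi\in\cS(G_p)$ put
\begin{gather*}
I(g,f,s)=\int_{H'\times R'}f(h^{-1}gr)\,\eta(r)\,|\det h|^{2s}\,dh\,dr,\\
\Orb(g,f)=\sgn\omega(g)\,I(g,f,0),\qquad \dOrb(g,f)=\sgn\omega(g)\,I'(g,f,0),\\
\Orb(\gamma,\phi)=\int_{H_p\times H_p}\phi(h^{-1}\gamma h')\,dh\,dh' ,
\end{gather*}
where $I'$ is the derivative in $s$. These integrals converge and are smooth on the regular set. Indeed, a conjugating element of $\GL_n$ and its inverse are recovered from the columns $x^je_0$ and the rows ${}^te_0x^j$, so that $\|h\|$ and $\|r\|$ are bounded by a power of $\|h^{-1}gr\|$, up to a locally bounded factor.

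We regard $\Orb(f)$ and $\Orb(\phi)$ as functions on $B$ and $B_p$. Every smooth function with compact support arises in this way. Since
\begin{equation}\label{eq:equivariance}
I(h^{-1}gr,f,s)=\eta(r)\,|\det h|^{-2s}I(g,f,s),
\end{equation}
the derivative $\dOrb(f)$ is a function on the subset of $B$ where $\Orb(f)$ vanishes.

\subsection{Measures}\label{sec:haar}

We give $G_p$, $H_p$, $K$ and $K_H$ the volumes defined by the restrictions of the trace form, and we fix any Haar measures on $H'$ and $R'$. The $G_p$ and $G'/R'\cong\{y:y\bar y=1\}$ are real forms of the $\bH\times\bH$-variety $\bG$. Their measures are absolute values of invariant algebraic volume forms, and the forms on $\bG$ and $\bH$ may be taken independent of $p$. The quotient form therefore gives one measure $db$ on $B$ such that
\begin{equation}\label{eq:weyl}
\int_G\Psi\,dg=\int\Big(\int_{L\times R}\Psi(h^{-1}g_br)\,dh\,dr\Big)db
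\end{equation}
for all $G_p$, and also for $G'$ once its Haar measure is suitably scaled. Here $b$ runs through $B_p$, resp.\ $B$, and $g_b$ is a representative of $b$.

\subsection{The Casimir operator}\label{sec:casimir}

Let $c_F$ be the eigenvalue on $F$ of the Casimir element $C_{\bG}$ of the trace form. On each $G$ put
$$
D=c_F-C_G,
$$
where $C_G$ is the Casimir operator of the form of section \ref{sec:groups}. The operator $D$ is bi-invariant and equal to its formal transpose. On $G_0$ it is $c_F$ plus the Laplace--Beltrami operator $\mathrm{div}\,\mathrm{grad}$ of the negative of the trace form, and $D\Theta=0$.

\begin{lemma}\label{lem:radial}
There is a differential operator $D_B$ on $B$ with
$$
\Orb(Df)=D_B\Orb(f),\qquad\Orb(D\phi)=D_B\Orb(\phi)
$$
for all $f\in\cS(G')$ and $\phi\in\cS(G_p)$. On an open set where $\Orb(f)=0$ we also have $\dOrb(Df)=D_B\dOrb(f)$.
\end{lemma}

\begin{proof}
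The operator $c_F-C_{\bG}$ preserves $\CC[\bB]\subset\CC[\bG]$, and so defines an algebraic differential operator $D_B$ on $\bB$. For $\Psi\in\CC[\bB]$ we get $D(\Psi\circ\inv)=(D_B\Psi)\circ\inv$ on $G_p$.

Let $Y_a$ be a basis of the Lie algebra of $\bG(\RR)$ with $\tr(Y_aY_b)=\epsilon_a\delta_{ab}$, $\epsilon_a=\pm1$. Let $l_a$ and $r_a$ be the derivatives along left and right multiplication by $Y_a$. Left multiplication of $g$ by $Y_a$, resp.\ $iY_a$, acts on holomorphic functions of $g\bar g^{-1}$ by $l_a-r_a$, resp.\ $i(l_a+r_a)$. Hence $C_{G'}$ acts on them by
$$
\tfrac14\sum_a\epsilon_a\big((l_a-r_a)^2+(l_a+r_a)^2\big)=C_{\bG},
$$
and $D(\Psi\circ\inv')=(D_B\Psi)\circ\inv'$. Both identities involve only the $2$-jet of $\Psi$ at a point, so they hold for all smooth $\Psi$ on $B$. Finally $D$ commutes with the integrals defining $I$ and $\Orb$, and $\sgn\omega$ is locally constant on the regular set.
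\end{proof}

\subsection{Transfer}\label{sec:transfer}

We call $f\in\cS(G')$ a \emph{pure transfer} of $\phi\in\cS(G_p)$ if $\Orb(f)=\Orb(\phi)$ on $B_p$ and $\Orb(f)=0$ on the rest of $B$. By Lemma \ref{lem:radial}, $Df$ is then a pure transfer of $D\phi$.

\begin{theorem}[Xue]\label{thm:xue}
For each $p$, the functions which admit a pure transfer are dense in $\cS(G_p)$.
\end{theorem}

This is the main local result of \cite{xue}, in the formulation of \cite[Theorem 3.4.3]{bp}. The transfer factor used there differs from $\sgn\omega$ by a non-zero constant on each $B_p$, which does not affect the statement.

\begin{remark}
If $\Delta$ is formed with rows in place of columns, as in \cite{zh14} and \cite{qiu}, then $\sgn\omega$ changes by $(-1)^p$ on $B_p$. With that convention the sign in Theorem \ref{thm:A} (ii) is reversed.
\end{remark}

\section{Estimates and uniqueness}\label{sec:estimates}

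Here $(G,L,R)$ is any of the triples of section \ref{sec:groups}. Lemma \ref{lem:Xi} is the estimate behind all later changes in the order of integration, and Lemma \ref{lem:unique} is the uniqueness statement from which Theorem \ref{thm:A} will follow.

\subsection{The basic estimate}

Let $\Xi$ be Harish-Chandra's spherical function of $G$.

\begin{lemma}\label{lem:Xi}
The integral $\int_L\Xi(h)(1+\log\|h\|)^2\,dh$ is finite. For large $N$,
$$
\int_{K_G}\int_R\|hkgr\|^{-N}\,dr\,dk\ll\|g\|^N\,\Xi(h)\qquad(g,h\in G).
$$
\end{lemma}

\begin{proof}
As a representation of $\bH$, the Lie algebra of $\bG$ is the sum of two copies of the adjoint representation, the standard representation, its dual, and a trivial line. Hence $\rho_G-2\rho_L$, extended from the positive chambers by Weyl invariance, is a norm on a maximal split subalgebra for $L$. The first assertion follows from the Cartan decomposition of $L$ and the bound $\Xi(\exp Y)\ll e^{-\rho_G(Y)}(1+|Y|)^d$.

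The representation $L^2(G/R)$ is tempered. For $G_p$ it is a restriction of the two-sided regular representation of $\U(n+1-p,p)$. For $G'$ it suffices to consider the derived group, and the criterion $\rho_{\mathfrak r}\leq\rho_{\mathfrak g/\mathfrak r}$ of \cite[Theorem 4.1]{bk} holds because $\mathfrak g/\mathfrak r\cong\mathfrak r$.

Put $\Phi=\|\cdot\|^{-N}$ and $\psi(g)=\int_R\Phi(gr)\,dr$. Submultiplicativity gives
$$
\Phi\ll\Phi*\Phi\ll\Phi^{1/2},\qquad\Phi(gy)\leq\|g\|^N\Phi(y).
$$
In particular $\|\psi\|^2_{L^2(G/R)}=\int_R\Phi*\Phi$ is finite for large $N$. Let $\theta$ be the bi-invariant probability measure on $K_Gh^{-1}K_G$. It commutes with $\Phi$ under convolution, since $(G,K_G)$ is a Gelfand pair. Up to a constant the integral in the lemma is
$$
\int_R(\theta*\Phi)(gr)\,dr\ll\int_R(\Phi*\theta*\Phi)(gr)\,dr\leq\|g\|^N\int_R\Phi*\theta*\Phi=\|g\|^N(\theta*\psi,\psi).
$$
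The vector $\psi$ is $K_G$-invariant, so the last inner product is at most $\Xi(h)\|\psi\|^2$ by \cite{chh}.
\end{proof}

Let $u$ be a measure on $G$ with $|u|\leq u_0$, where $u_0$ is left invariant under $K_G$. For $\phi\in\cS(G)$ the lemma gives
\begin{equation}\label{eq:basic}
\int_G\int_{L\times R}|\phi(h^{-1}gr)|\,(1+\log\|h\|)^2\,dh\,dr\,d|u|(g)\ll\sup_g\|g\|^N|\phi(g)|\cdot\int_G\|g\|^Ndu_0 .
\end{equation}
This applies in particular when $u$ is a Schwartz function, or a bounded multiple of the Haar measure of $K_G$.

\begin{corollary}\label{cor:L2}
The $L^2$-norm of $\Orb(\phi)$ is bounded by a continuous seminorm of $\phi\in\cS(G)$. For $f\in\cS(G')$ the same holds for the $L^2$-norm of $\dOrb(f)$ on the zero set of $\Orb(f)$.
\end{corollary}

\begin{proof}
The first assertion is \eqref{eq:basic} for $u=|\phi|\,dg$, combined with \eqref{eq:weyl}. For the second put $\ell(h)=\log|\det h|^2$, and let $\theta_b$ be the measure $|f(h^{-1}g_br)|\,dh\,dr$. If $\Orb(b,f)=0$, we may subtract any constant $\ell(h')$ from $\ell(h)$ in the integral for $\dOrb(b,f)$. We apply Cauchy--Schwarz and then average over $h'$ with respect to $\theta_b$. This gives
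$$
|\dOrb(b,f)|^2\leq\iint\big(\ell(h)-\ell(h')\big)^2\,d\theta_b\,d\theta_b .
$$
By \eqref{eq:weyl} the integral of the right side over $B$ is
$$
\int_{G'}|f(g)|\int_{H'\times R'}|f(h^{-1}gr)|\,\ell(h)^2\,dh\,dr\,dg,
$$
and \eqref{eq:basic} applies.
\end{proof}

\subsection{Functions of $D$}\label{sec:multipliers}

By Fourier inversion the elements of $\cM$ are the functions
$$
m(\lambda)=\int_\RR\hat m(\tau)\cos(\tau\sqrt\lambda)\,d\tau,
$$
where $\hat m$ is smooth and even, and each derivative of $\hat m$ decays faster than every exponential. We write $\lambda m$ for the function $\lambda\mapsto\lambda m(\lambda)$.

A distribution on $G$ which is $K_G$-finite on the right is a component of a generalized section of a homogeneous vector bundle on $G/K_G$. On such a bundle $D$ is the Bochner Laplacian plus a parallel symmetric endomorphism. It is therefore elliptic, self-adjoint and bounded below, and its functions are defined by the spectral theorem. We use two standard consequences.

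\begin{itemize}
\item[(M1)] Let $u$ be right $K_G$-finite with compact support. Then $\cos(\tau\sqrt D)u$ propagates with speed one, and its Sobolev norms grow at most exponentially in $\tau$. By elliptic estimates, $m\mapsto m(D)u$ is a continuous map $\cM\to\cS(G)$, and $m(D)u$ has compact support if $\hat m$ has \cite{cgt}.
\item[(M2)] Let $u=\rho(k)\,dk$ with a $K_G$-finite function $\rho$ on $K_G$, and let $P_t$ be the scalar heat kernel of $G/K_G$. Then $|e^{-tD}u|\ll P_t$ for $0<t\leq1$ \cite{hsu}, and $e^{-tD}u\to u$ weakly as $t\to0$. By the Gaussian upper bound \cite{ly}, for every $N$ the integral $\int\|g\|^NP_t\,dg$ is bounded for $0<t\leq1$, and so is $\|g\|^NP_t(g)$ outside any neighbourhood of $K_G$.
\end{itemize}

For $u$ as in (M2) and $G=G'$ we deduce that
\begin{equation}\label{eq:limit}
\lim_{t\to0}\int_{G'}(e^{-tD}u)(g)\,I^{(j)}(g,f,0)\,dg=\int_{K'}I^{(j)}(k,f,0)\,du(k)\qquad(j=0,1).
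\end{equation}
Indeed, by \eqref{eq:basic} we may integrate over $h\in H'$ last. For fixed $h$ the integral over $R'$ is a continuous function of $g$ of moderate growth, so the limit exists by (M2). Lemma \ref{lem:Xi} provides an integrable majorant in $h$.

\subsection{Uniqueness}

\begin{lemma}\label{lem:unique}
Let $\cE\colon\cM\times\cS(G)\to\CC$ be a continuous bilinear form. Suppose that for all $\phi$ in a dense subspace of $\cS(G)$
$$
\cE(\lambda m,\phi)=\cE(m,D\phi)\quad(m\in\cM),\qquad\lim_{t\to0}\cE(m_t,\phi)=0 .
$$
Then $\cE=0$.
\end{lemma}

\begin{proof}
The first identity extends to all $\phi$ by continuity. We show that the second does too. There are $N$ and a continuous seminorm $|\cdot|_*$ with $|\cE(m_t,\phi)|\leq t^{-N}|\phi|_*$ for $0<t\leq1$. The $j$-th derivative of $\cE(m_t,\phi)$ in $t$ is $(-1)^j\cE(m_t,D^j\phi)$. Taylor's formula at $t=1$ gives
$$
|\cE(m_t,\phi)|\leq\sum_{j\leq N}|D^j\phi|_*+|D^{N+1}\phi|_*\int_t^1(t'-t)^Nt'^{-N}\,dt' .
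$$
The last integral is at most $1$. So the functionals $\cE(m_t,\cdot)$ are equicontinuous, and they tend to zero on all of $\cS(G)$.

Now let $\phi\in C_c^\infty(G)$ be right $K_G$-finite. The smooth function
$$
Q(\tau,\sigma)=\cE\big(m_t\cos(\tau\sqrt\lambda),\,\cos(\sigma\sqrt D)\phi\big)
$$
is even in each variable and satisfies $\partial_\tau^2Q=\partial_\sigma^2Q$. By d'Alembert's formula $Q(\tau,0)=Q(0,\tau)$. We integrate against $\hat m(\tau)$, which is permitted by the exponential bounds in (M1), and obtain
$$
\cE(m_tm,\phi)=\cE(m_t,m(D)\phi).
$$
As $t\to0$ we have $m_tm\to m$ in $\cM$, while the right side tends to zero. Hence $\cE(m,\phi)=0$, and such $\phi$ are dense in $\cS(G)$.
\end{proof}

\section{The two measures}\label{sec:measures}

We define the measure $\mu$ on $K'\subset G'$, and we express $\Int_m$ through a measure $\nu$ on $K\subset G_1$.

\subsection{The linear side}

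\begin{lemma}\label{lem:coe}
There is $c_0>0$ such that the image under $\inv'$ of the measure $c_0|\omega(k)|\,dk$ on $K'$ is the restriction of $db$ to $B_0$.
\end{lemma}

\begin{proof}
A regular $x\in\U(n+1)$ is determined up to conjugation by $\U(n)$ by its eigenvalues $z_j$ and the squared lengths $w_j$ of the components of $e_0$ in the eigenlines. We describe measures by their densities, up to constants, on the product of the torus and the simplex. Put $V=\prod_{i<j}|z_i-z_j|$.

By \eqref{eq:weyl}, $db$ on $B_0$ is a multiple of the image of the Haar measure of $\U(n+1)$. Its density is $V^2$, by Weyl's integration formula and because the squared moduli of the coordinates of a random complex unit vector are uniform on the simplex.

For $k\in K'$ the matrix $x_k=\tilde k\,{}^t\tilde k$ has the invariant distribution on symmetric unitary matrices. By the integration formula for $\U(n+1)/\mathrm O(n+1)$, its eigenvalues have density $V$ and its eigenvectors form an independent random orthogonal matrix. The density of $(z,w)$ is therefore $V\prod w_j^{-1/2}$. Finally $|\omega(k)|=|\Delta(x_k)|=V\prod w_j^{1/2}$, by Vandermonde's determinant.
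\end{proof}

We put
\begin{equation}\label{eq:mu}
\mu=c_0\,\omega(k)\,\Theta(k\bar k^{-1})\,dk\quad\text{on }K',\qquad f_m=m(D)\mu .
\end{equation}
The density is a polynomial in the entries of $k$ and $\bar k$, so (M1) and (M2) apply to $\mu$. By Lemma \ref{lem:coe},
\begin{equation}\label{eq:muorb}
\int_{K'}I(k,f,0)\,d\mu=\int_{B_0}\Theta\Orb(f)\,db,\qquad
\int_{K'}I'(k,f,0)\,d\mu=\int_{B_0}\Theta\dOrb(f)\,db,
\end{equation}
where in the second formula we assume $\Orb(f)=0$ on $B_0$.

\subsection{The Green current}\label{sec:current}

The flat bundle $F$ on $X$ is a polarized complex variation of Hodge structure \cite{zu81}. At the base point the Hodge metric is $(\ ,\ )$, the Hodge decomposition is given by the cocharacter of $\bH$ which scales $e_n$, and the polarization is $\langle w,w'\rangle=(w,\vartheta w')$ for the reflection $\vartheta\in\bH$ in $e_n$. In particular $v$ has type $(0,0)$ along $Z$, and $\langle w,v\rangle=(w,v)$.

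Let $d=d'+d''$ be the decomposition of the flat differential by total Hodge type, and put $dd^c=\frac i{2\pi}d'd''$. The K\"ahler identities
$$
[\Lambda,d'']=-i\,d'^*,\qquad\Box=2(d'd'^*+d'^*d')
$$
hold with coefficients \cite[\S2]{zu79}. They give $4\pi\,dd^c\Lambda a=-\Box a$ for every closed current $a$ of pure type. Taking $a=m^\flat(\Box)\delta_Z$ we obtain
$$
dd^c\cG_m+m(0)\,\delta_Z=m(\Box)\,\delta_Z .
$$
The meaning of $m^\flat(\Box)\delta_Z$ on the non-compact space $X$ is made explicit in the proof of Lemma \ref{lem:period}.

Let $\liep_H\subset\liep$ be the tangent spaces of $Z$ and $X$ at the base point. Let $\zeta\in\bigwedge^{2n-2}\liep_H$ be the positively oriented unit vector. Let $\varpi$ be the K\"ahler form of $\liep_H^\perp$, pulled back to $\liep$ by the orthogonal projection. For $k\in K$ put
\begin{equation}\label{eq:j}
j(k)=\frac{\varpi^{n-1}}{(n-1)!}(k\zeta)=\|\zeta\wedge k\zeta\| .
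\end{equation}
Both expressions are the length of the projection of $k\zeta$ to $\bigwedge^{2n-2}\liep_H^\perp$. For the first this is Wirtinger's equality, the projection being complex linear. The first expression shows that $j$ is $K$-finite. We put
\begin{equation}\label{eq:nu}
\nu=\frac{4\pi}{\vol(K_H)^2}\,j(k)\,\Theta(k)\,dk\quad\text{on }K,\qquad w_m=m^\flat(D)\nu .
\end{equation}
We have
\begin{equation}\label{eq:split}
m^\flat=m(0)\int_0^1m_t\,dt+\frac{m(0)m_1-m}{\lambda},
\end{equation}
and the last term is an element of $\cM$ which depends continuously on $m$. By (M1) and (M2), the function $w_m$ is smooth off $K$ and rapidly decreasing away from $K$. Moreover \eqref{eq:basic} applies to $u=w_m\,dg$, with a bound continuous in $m$.

\begin{lemma}\label{lem:period}
For regular $\gamma\in G_1$ we have $\Int_m(\gamma)=\Orb(\gamma,w_m)$. The integrals converge absolutely and are continuous in $\gamma$.
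\end{lemma}

\begin{proof}
An $F$-valued current on $X$ is a generalized function $a$ on $G_1$ with values in $\bigwedge\liep^*\otimes F$ such that $a(gk)=k^{-1}a(g)$. By Kuga's lemma \cite[II.2.5]{bw}, $\Box$ acts on its components as $D$. Integration over $G_1$, resp.\ $H_1$, is $\vol(K)$, resp.\ $\vol(K_H)$, times integration over $X$, resp.\ $Z$. Therefore $\delta_Z$ is $\vol(K_H)^{-1}$ times the integral over $H_1$ of the left translates of the vector valued measure
$$
k^{-1}\Big(\frac{\varpi^n}{n!}\otimes v\Big)\,dk\quad\text{on }K .
$$
The current $m^\flat(\Box)\delta_Z$ is obtained by applying $m^\flat(D)$ to this measure before integrating over $H_1$.

The operator $\Lambda$ commutes with $K$ and sends $\varpi^n/n!$ to $\varpi^{n-1}/(n-1)!$. The flat section $\gamma v$ has the value $v$ at the points $\gamma h'$, $h'\in H_1$. Hence the period of a form $a$ over $\gamma Z$ is
$$
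\vol(K_H)^{-1}\int_{H_1}\big(a(\gamma h')(\zeta),v\big)\,dh' .
$$
The component of $k^{-1}(\varpi^{n-1}/(n-1)!\otimes v)$ which enters here is $j(k)\Theta(k)$. This proves the formula.

No element of $K$ is regular, since $\tilde k$ preserves $\langle e_0,\dots,e_{n-1}\rangle$. So the orbits of a compact set of regular elements avoid a neighbourhood of $K$. Convergence and continuity follow from the rapid decay, as in section \ref{sec:orbits}.
\end{proof}

\section{The wall between $B_0$ and $B_1$}\label{sec:wall}

Let $\Sigma$ be the set of $g\in G_0$ for which $\CC[\tilde g]e_0$ has dimension $n$, and $\Sigma_2$ the set for which the dimension is smaller. Their union is the complement of the regular set. We determine the behaviour of the linear orbital integrals near the image of $\Sigma$ (Lemma \ref{lem:germ}), and the Riemannian measure of $\Sigma$ (Lemma \ref{lem:area}).

\subsection{Coordinates}\label{sec:coordinates}

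For $g\in\Sigma$ the orthogonal complement of $\CC[\tilde g]e_0$ is the only eigenline of $\tilde g$ in $\langle e_1,\dots,e_n\rangle$. Moving it to $\CC e_n$ shows that $\Sigma=H_0(K\cap\Sigma)H_0$. Almost every element of $K$ lies in $\Sigma$.

Fix $k\in K\cap\Sigma$, and a number $\xi$ of absolute value one which is not an eigenvalue of $\tilde k$. The Cayley transform
$$
y=i(\xi+x)(\xi-x)^{-1}
$$
commutes with conjugation and preserves $\CC[x]e_0$. It turns the condition $x\bar x=1$ into $y=\bar y$, and unitarity for a hermitian form into self-adjointness. We work over a small compact neighbourhood of $\inv(k)$ in $\bB(\RR)$. There the real symmetric matrix $({}^te_0y^{a+b}e_0)_{0\leq a,b\leq n-1}$ is positive definite.

Let $Q_0=1,\dots,Q_{n-1}$ be the orthonormal polynomials for these moments, with positive leading coefficients. Put $v_j=Q_j(y)e_0$ and $v_j^*={}^te_0Q_j(y)$ for $j<n$. Complete them to dual bases by $v_n$ and $v_n^*$, so that
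\begin{equation}\label{eq:projector}
v_nv_n^*=1-\sum_{j<n}v_jv_j^* .
\end{equation}
In the basis $v_0,\dots,v_n$ the matrix $y$ is tridiagonal. We denote it by $y(u,\alpha,\beta)$, where $\alpha$ and $\beta$ are the entries in the positions $(n,n-1)$ and $(n-1,n)$, and $u\in\RR^{n+1}\times\RR_{>0}^{n-1}$ consists of the diagonal and the remaining off-diagonal entries, which are symmetric. Then $u$ and $q=\alpha\beta$ are coordinates on $\bB(\RR)$, and $\Delta(y(u,\alpha,\beta))$ is a positive multiple of $\alpha$.

If $y$ is real, we have written $y=r^{-1}y(u,\alpha,\beta)r$ with $r\in\GL_n(\RR)$ and $r^{-1}e_j=v_j$. This is unique up to the subgroup $\RR^\times$ which scales $e_n$. By \eqref{eq:projector}, if $|r^{-1}e_n|$ stays in a compact subset of $\RR_{>0}$, then $r^{\pm1}$, $\alpha$ and $\beta$ are bounded by a polynomial in the entries of $y$.

If $y$ is self-adjoint, then $v_0,\dots,v_{n-1}$ are orthonormal, so $p\leq1$. We may take $r\in H_p$, uniquely up to $\U(1)$, and then $\beta=(-1)^p\bar\alpha$. Again $r$ is polynomially bounded, by \eqref{eq:projector}. We draw three conclusions.
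\begin{itemize}
\item[(a)] Near $\inv(k)$, the set $B_0$ is given by $q>0$ and the set $B_1$ by $q<0$.
\item[(b)] For $\phi\in\cS(G_1)$ the integral $\Orb(\cdot,\phi)$ converges and is continuous near $k$.
\item[(c)] The set $\Sigma$ is the submanifold $\alpha=0$ of $G_0$, of codimension two. If $\varrho$ is the distance to $\Sigma$, then locally $q\asymp\varrho^2$ on $G_0$.
\end{itemize}

\subsection{The germ}

The next lemma follows by descent from the familiar expansion of orbital integrals in the case $n=1$.

\begin{lemma}\label{lem:germ}
Let $f\in\cS(G')$. Near $\inv(k)$ the function $\Orb(f)$ is bounded, and it has a continuous limit $J(u)$ as $q\to0$ from below. If $\Orb(f)=0$ on $B_0$, then
$$
\dOrb(f)=J(u)\log q+O(1)\qquad(q>0).
$$
\end{lemma}

\begin{proof}
We use representatives $g=(1,z)$, so that $x=z\bar z^{-1}$. We have
$$
\Delta(y)=(2i\xi)^{n(n+1)/2}\det(\xi-x)^{-n}\Delta(x).
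$$
Hence $\omega(1,z)/\Delta(y)$ extends to a continuous real function without zeros on the domain of the Cayley transform. Let $\kappa(z)$ be its sign. It changes by $\sgn(\det r_1\det r_2)^n$ under $z\mapsto r_1^{-1}zr_2$. Therefore
$$
\varphi_s(y)=\kappa(z)\int_{H'}\int_{\GL_{n+1}(\RR)}f(h^{-1},h^{-1}zr_2)\,\sgn(\det r_2)^n\,|\det h|^{2s}\,dr_2\,dh
$$
depends only on $y$. It is holomorphic in $s$, and over our compact set of invariants it is rapidly decreasing in $y$ with all its derivatives. The substitution $h\mapsto r_1h$ gives
\begin{equation}\label{eq:inhomogeneous}
\sgn\omega(g)\,I(g,f,s)=\sgn\Delta(y)\int_{\GL_n(\RR)}\varphi_s(r^{-1}yr)\,\sgn(\det r)\,|\det r|^{2s}\,dr .
\end{equation}

Choose $\chi\in C_c^\infty(\RR_{>0})$ with $\int_{\RR^\times}\chi(|a|)\,d^\times a=1$, and put
$$
\psi_s(u,\alpha,\beta)=\int_{\GL_n(\RR)}\varphi_s\big(r^{-1}y(u,\alpha,\beta)r\big)\sgn(\det r)\,|\det r|^{2s}\,\chi(|r^{-1}e_n|)\,dr .
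$$
By the polynomial bounds of section \ref{sec:coordinates}, this function and its derivatives are rapidly decreasing in $(\alpha,\beta)$ on the region where $|\alpha\beta|$ is small. Conjugation by $a\in\RR^\times$ sends $(\alpha,\beta)$ to $(\alpha/a,a\beta)$. For $y=y(u,1,q)$, and after the substitution $a\mapsto1/a$, the right side of \eqref{eq:inhomogeneous} is therefore
$$
\int_{\RR^\times}\psi_s(u,a,q/a)\,\sgn(a)\,|a|^{-2s}\,d^\times a .
$$

We split this integral at $|a|=|q|^{1/2}$. In the outer part we replace $q/a$ by $0$, combine $a$ with $-a$, and extend the integral down to $0$. Each of the two modifications costs $O(|q|^{1/2-|s|})$. In the inner part we substitute $a\mapsto q/a$, which produces the factor $\sgn(q)|q|^{-2s}$, and proceed in the same way. Uniformly for $|s|\leq\frac1{12}$ the result is
$$
A_1(u,s)+\sgn(q)\,|q|^{-2s}A_2(u,s)+O(|q|^{1/4}),
$$
where
\begin{align*}
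A_1(u,s)&=\int_0^\infty\big(\psi_s(u,a,0)-\psi_s(u,-a,0)\big)a^{-2s}\,d^\times a,\\
A_2(u,s)&=\int_0^\infty\big(\psi_s(u,0,a)-\psi_s(u,0,-a)\big)a^{2s}\,d^\times a
\end{align*}
are continuous in $u$ and holomorphic in $s$. Thus $J=A_1-A_2$ at $s=0$. If $\Orb(f)=0$ for $q>0$, then $A_1=-A_2$ at $s=0$, so $J=-2A_2$. By Cauchy's estimate we may differentiate the expansion at $s=0$, and we find $\dOrb(f)=-2A_2(u,0)\log q+O(1)$.
\end{proof}

\subsection{The measure of the wall}

The function $j$, which came from the operator $\Lambda$ in section \ref{sec:current}, now reappears as a Jacobian.

\begin{lemma}\label{lem:area}
Let $\Psi$ be a function on $\Sigma$, bi-invariant under $H_0$, and non-negative or integrable. For the Riemannian measure on $\Sigma$,
$$
\frac1{\vol(H_0)^2}\int_\Sigma\Psi=\frac1{\vol(K_H)^2}\int_K\Psi(k)\,j(k)\,dk .
$$
\end{lemma}

\begin{proof}
By the uniqueness of the eigenline, multiplication is a bijection
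$$
H_0\times_{K_H}(K\cap\Sigma)\times_{K_H}H_0\longrightarrow\Sigma .
$$
The Lie algebras of $G_0$ and $H_0$ are the orthogonal sums $\mathfrak k\oplus i\liep$ and $\mathfrak k_H\oplus i\liep_H$. At $(1,k,1)$ the differential is
$$
i\liep_H\oplus\mathfrak k\oplus i\liep_H\longrightarrow\mathfrak k\oplus i\liep,\qquad(Y,Y_0,Y')\longmapsto\mathrm{Ad}(k^{-1})Y+Y_0+Y' .
$$
It multiplies volumes by $\|k^{-1}\zeta\wedge\zeta\|$, which is $j(k)$ by \eqref{eq:j}.
\end{proof}

\section{Green's formula on the compact form}\label{sec:greenformula}

We integrate by parts on $G_0$ against $\Theta$. The outcome is Proposition \ref{prop:boundary}, which links the linear side to the measure $\nu$.

\begin{lemma}\label{lem:green}
Let $\Psi,\Psi_1\in L^2(G_0)$ be smooth on the regular set, with $D\Psi=\Psi_1$ there. Suppose that $\Psi=(a+o(1))\log\varrho$ as $\varrho\to0$, locally uniformly along $\Sigma$, for a continuous integrable function $a$ on $\Sigma$. Then
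$$
\int_{G_0}\Psi_1\Theta=-2\pi\int_\Sigma a\,\Theta .
$$
\end{lemma}

\begin{proof}
We first show that for $\psi\in C_c^\infty(G_0\smallsetminus\Sigma_2)$
\begin{equation}\label{eq:local}
\int_{G_0}\Psi\,D\psi=\int_{G_0}\Psi_1\psi+2\pi\int_\Sigma a\,\psi .
\end{equation}
We may assume that $\psi$ is supported near a point of $\Sigma$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put $\chi_\epsilon=\chi(\log\varrho/\log\epsilon)$. As $\epsilon\to0$,
$$
\int\Psi\,D\big((1-\chi_\epsilon)\psi\big)=\int\Psi_1(1-\chi_\epsilon)\psi\longrightarrow\int\Psi_1\psi .
$$
Since $\Sigma$ has codimension two, the Laplacian of $\log\varrho$ is $O(\varrho^{-1})$. So $D(\chi_\epsilon\psi)$, which is supported in $\varrho\leq\epsilon$, equals
$$
\psi\cdot\frac{\chi''(\log\varrho/\log\epsilon)}{\varrho^2\log^2\epsilon}+O(\varrho^{-1}).
$$
In polar coordinates normal to $\Sigma$, the integral of this function against $\Psi$ tends to
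$$
-2\pi\int_\RR\tau\chi''(\tau)\,d\tau\cdot\int_\Sigma a\,\psi=2\pi\int_\Sigma a\,\psi .
$$
This proves \eqref{eq:local}.

If $g\in\Sigma_2$, then $\tilde g$ preserves a plane in $\langle e_1,\dots,e_n\rangle$. The pairs consisting of such a plane and a unitary matrix preserving it form a compact manifold of dimension
$$
4(n-2)+4+(n-1)^2=(n+1)^2-4 .
$$
Hence the $\epsilon$-neighbourhood $T_\epsilon$ of $\Sigma_2$ has volume $O(\epsilon^4)$. (For $n=1$ it is empty.) By mollification choose $0\leq\theta_\epsilon\leq1$, supported in $T_\epsilon$ and equal to $1$ near $\Sigma_2$, whose derivatives of order $j$ are $O(\epsilon^{-j})$. Then $D(\theta_\epsilon\Theta)$ is bounded in $L^2(G_0)$. Since $D\Theta=0$,
$$
\Big|\int\Psi\,D\big((1-\theta_\epsilon)\Theta\big)\Big|=\Big|\int\Psi\,D(\theta_\epsilon\Theta)\Big|\ll\|\Psi\|_{L^2(T_\epsilon)}\longrightarrow0 .
$$
We apply \eqref{eq:local} to $\psi=(1-\theta_\epsilon)\Theta$ and pass to the limit on the right by dominated convergence.
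\end{proof}

For $f\in\cS(G')$ with $\Orb(f)=0$ on $B_0$, and for $\phi\in\cS(G_p)$ with $p\geq1$, put
$$
T(f)=\int_{B_0}\Theta\dOrb(f)\,db,\qquad
S(\phi)=\begin{cases}\int_K\Orb(k,\phi)\,d\nu(k)&(p=1),\\0&(p\geq2).\end{cases}
$$
These integrals converge absolutely, by Corollary \ref{cor:L2} and \eqref{eq:basic}.

\begin{proposition}\label{prop:boundary}
\begin{itemize}
\item[(i)] For every $f\in\cS(G')$ we have $\int_{B_0}\Theta\Orb(Df)\,db=0$.
\item[(ii)] If $f$ is a pure transfer of $\phi\in\cS(G_p)$, $p\geq1$, then $T(Df)=-S(\phi)$.
\end{itemize}
\end{proposition}

\begin{proof}
We lift functions from $B_0$ to $G_0$. By \eqref{eq:weyl} this multiplies integrals by $\vol(H_0)^2$.

For (i) take $\Psi=\Orb(f)$ and $\Psi_1=\Orb(Df)$. By Lemma \ref{lem:radial}, Corollary \ref{cor:L2} and Lemma \ref{lem:germ}, the hypotheses of Lemma \ref{lem:green} hold with $a=0$.

For (ii) take $\Psi=\dOrb(f)$ and $\Psi_1=\dOrb(Df)$. Both $\Orb(f)$ and $\Orb(Df)$ vanish on $B_0$, so the same three results apply. By (c) of section \ref{sec:coordinates} they give $a=2J$. If $p\geq2$, then $\Orb(f)=0$ on $B_1$, so $J=0$. If $p=1$, then $J(k)=\Orb(k,\phi)$ for $k\in K\cap\Sigma$, by (a) and (b). This function is integrable on $\Sigma$ by Lemma \ref{lem:area} and \eqref{eq:basic}. Lemmas \ref{lem:green} and \ref{lem:area} now yield
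$$
T(Df)=-\frac{4\pi}{\vol(H_0)^2}\int_\Sigma J\,\Theta=-\frac{4\pi}{\vol(K_H)^2}\int_K\Orb(k,\phi)\,j(k)\,\Theta(k)\,dk,
$$
which is $-S(\phi)$ by \eqref{eq:nu}.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

We apply Lemma \ref{lem:unique} twice, on $G'$ for the values and on $G_p$ for the derivatives.

\subsection{Reciprocity}

For $f_1,f_2\in\cS(G')$ put
$$
[f_1,f_2]=\int_{G'}f_1(g)\,I(g,f_2,0)\,dg,\qquad\{f_1,f_2\}=\int_{G'}f_1(g)\,I'(g,f_2,0)\,dg .
$$
By \eqref{eq:basic} both converge absolutely as integrals over $G'\times H'\times R'$. Integrating by parts in $g$ for fixed $h$ and $r$, we get
\begin{equation}\label{eq:symmetry}
[Df_1,f_2]=[f_1,Df_2],\qquad\{Df_1,f_2\}=\{f_1,Df_2\}.
\end{equation}
By \eqref{eq:weyl} and \eqref{eq:equivariance},
\begin{equation}\label{eq:brackets}
\begin{aligned}
[f_1,f_2]&=\int_B\Orb(f_1)\Orb(f_2)\,db,\\
\{f_1,f_2\}&=\int_B\big(\Orb(f_1)\dOrb(f_2)-\dOrb(f_1)\Orb(f_2)\big)\,db .
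\end{aligned}
\end{equation}
The two derivatives are taken at the same representative of $b$, and the integrand does not depend on its choice.

\subsection{The values}

For $m\in\cM$ and $f\in\cS(G')$ put
$$
\cE(m,f)=[f_m,f]-m(0)\int_{B_0}\Theta\Orb(f)\,db .
$$
This bilinear form is continuous, by (M1) and Corollary \ref{cor:L2}. We have $f_{\lambda m}=Df_m$, and $\lambda m$ vanishes at $0$. So \eqref{eq:symmetry} and Proposition \ref{prop:boundary} (i) give
$$
\cE(\lambda m,f)=[f_m,Df]=\cE(m,Df).
$$
By \eqref{eq:limit} and \eqref{eq:muorb}, $\cE(m_t,f)\to0$ as $t\to0$. Hence $\cE=0$ by Lemma \ref{lem:unique}. Since $\Orb(f)$ can be any element of $C_c^\infty(B)$, \eqref{eq:brackets} shows that $\Orb(f_m)=m(0)\,\Theta\cdot1_{B_0}$. This is part (i).

\subsection{The derivatives}

Fix $p\geq1$, and put $\Int_m=0$ on $B_p$ if $p\geq2$. By part (i), $\dOrb(f_m)$ is a function on $B_p$. For $\phi\in\cS(G_p)$ put
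$$
\cE'(m,\phi)=\int_{B_p}\dOrb(f_m)\Orb(\phi)\,db,\qquad
\cE''(m,\phi)=\int_{B_p}\Int_m\cdot\Orb(\phi)\,db .
$$
We claim that $\cE'+\cE''$ satisfies the hypotheses of Lemma \ref{lem:unique}.

\emph{The linear side.} The form $\cE'$ is continuous by (M1) and Corollary \ref{cor:L2}. Suppose that $\phi$ has a pure transfer $f$. Then $\Orb(f_m)$ is supported on $B_0$ and $\Orb(f)$ on $B_p$, so \eqref{eq:brackets} reads
\begin{equation}\label{eq:reciprocity}
\{f_m,f\}=m(0)\,T(f)-\cE'(m,\phi).
\end{equation}
We apply this to $(\lambda m,\phi)$ and to $(m,D\phi)$. The left sides agree by \eqref{eq:symmetry}. With Proposition \ref{prop:boundary} (ii) we obtain
\begin{equation}\label{eq:linear}
\cE'(m,D\phi)-\cE'(\lambda m,\phi)=m(0)\,T(Df)=-m(0)\,S(\phi).
\end{equation}
Moreover $\{f_{m_t},f\}\to T(f)$ as $t\to0$, by \eqref{eq:limit} and \eqref{eq:muorb}. So \eqref{eq:reciprocity} gives $\cE'(m_t,\phi)\to0$.

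\emph{The unitary side.} Let $p=1$. By Lemma \ref{lem:period} and \eqref{eq:weyl},
$$
\cE''(m,\phi)=\int_{H_1\times H_1}\int_{G_1}w_m(g)\,\phi(h^{-1}gh')\,dg\,dh\,dh' .
$$
By \eqref{eq:split} and \eqref{eq:basic} this converges absolutely and is continuous in $(m,\phi)$. As distributions on $G_1$,
$$
Dw_m=m(0)\nu-m(D)\nu,\qquad w_{\lambda m}=-m(D)\nu .
$$
Integrating by parts in $g$ for fixed $h$ and $h'$, we obtain
\begin{equation}\label{eq:unitary}
\cE''(m,D\phi)-\cE''(\lambda m,\phi)=m(0)\,S(\phi).
\end{equation}
Since $w_{m_t}=\int_0^te^{-t'D}\nu\,dt'$, (M2) and \eqref{eq:basic} give $\cE''(m_t,\phi)=O(t)$. For $p\geq2$ all of this holds trivially, both $\cE''$ and $S$ being zero.

The right sides of \eqref{eq:linear} and \eqref{eq:unitary} cancel, and the functions $\phi$ with a pure transfer are dense by Theorem \ref{thm:xue}. This proves the claim, so $\cE'+\cE''=0$. The continuous function $\dOrb(f_m)+\Int_m$ on $B_p$ is therefore orthogonal to $C_c^\infty(B_p)$, and it vanishes. This proves (ii) and (iii). \qed

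\section{Heights on compact Shimura varieties}\label{sec:global}

We define the two sides of Theorem \ref{thm:B}, choose $m$ so that the periodization of $\cG_m$ is the harmonic Green current, and compare the two sums over orbits.

\subsection{The two distributions}\label{sec:globaldefs}

Let $W$ be as in section \ref{sec:introglobal}, and let $e_0$ have norm $1$. Put $\mathrm G=\U(W)\times\U(Ee_0\oplus W)$ and $\mathrm H=\U(W)$, and let $\Af$ be the finite adeles of $E^+$. Both groups are anisotropic, so
$$
M=\mathrm G(E^+)\backslash X\times\mathrm G(\Af)/U
$$
is a compact K\"ahler manifold. It carries the polarized variation of Hodge structure $\bigotimes_{w\mid\infty}F_w$, in which the factors with $w\neq w_0$ are unitary. Let $v_w$ and $\Theta_w$ be attached to $F_w$ as in section \ref{sec:introlocal}, and put $v'=\bigotimes_{w\neq w_0}v_w$.

Let $\varphi=\otimes\varphi_w$ be a bi-$U$-invariant function on $\mathrm G(\Af)$ with compact support, one of whose factors is supported on regular elements. Up to a volume factor, the translate of the diagonal cycle by $\varphi$ is the current on $M$ whose restriction to $X\times\{g\}$ is
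\begin{equation}\label{eq:cycle}
\delta_\varphi=\sum_{\gamma\in\mathrm H(E^+)\backslash\mathrm G(E^+)}\Big(\int_{\mathrm H(\Af)}\varphi(h^{-1}\gamma g)\,dh\Big)\,\gamma^*(\delta_Z\otimes v').
\end{equation}
Let $\Box^{-1}$ be the Green operator of $M$, which is zero on harmonic forms, and put $\cG_\varphi=4\pi\Lambda\Box^{-1}\delta_\varphi$. By the K\"ahler identities $dd^c\cG_\varphi+\delta_\varphi$ is harmonic, and $\cG_\varphi$ is orthogonal to the harmonic forms. It is thus the normalized harmonic Green current. By the condition on the support of $\varphi$, the diagonal cycle does not meet the support of $\delta_\varphi$, and we put
$$
\hgt_{w_0}(\varphi)=\int_{\mathrm H(E^+)\backslash Z\times\mathrm H(\Af)}\langle\cG_\varphi,v_{w_0}\otimes v'\rangle .
$$

At the finite places, orbital integrals and pure transfers are defined as in section \ref{sec:setting}, with the quadratic character of $E/E^+$ in place of the sign. We use the usual transfer factors formed from $\Delta$. One of them is multiplied by a constant, so that together with $\sgn\omega$ at the archimedean places their product is $1$ on rational regular elements. Pure transfers $f'_w$ of the $\varphi_w$ exist by \cite{zh14}, and almost all of them can be taken to be units by \cite{yun}. A Gaussian of weight $F_w$ is a Schwartz function with orbital integrals $\Theta_w\cdot1_{B_0}$, for instance one from Theorem \ref{thm:A} (i). We put
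$$
\partial J_{w_0}(f')=\sum_g\dOrb(g,f'_{w_0})\prod_{w\neq w_0}\Orb(g,f'_w),
$$
where $g$ runs through the regular orbits of $\bH(E)\times\bG(E^+)$ in $\bG(E)$.

\subsection{The multiplier}

Let $\lambda_1\leq\lambda_2\leq\dots$ be the non-zero eigenvalues of $\Box$ on forms of degree $2n$ on $M$, with the given coefficients.

\begin{lemma}\label{lem:multiplier}
There is $m\in\cM$ with $m(0)=1$ and $m^\flat(\Box)=\Box^{-1}$ on currents of degree $2n$ on $M$.
\end{lemma}

\begin{proof}
By Weyl's law $\sum\lambda_j^{-N}$ converges for some integer $N\geq2$. Put
$$
m(\lambda)=\exp(-\lambda^{N+1})\prod_j\big(1-(\lambda/\lambda_j)^N\big).
$$
The product is at most $\exp(c|\lambda|^N)$ in absolute value, and on every horizontal strip $\mathrm{Re}\,z^{2N+2}\geq\frac12|z|^{2N+2}-O(1)$. Hence $m\in\cM$. We have $m(0)=1$, $m'(0)=0$ and $m(\lambda_j)=0$. Therefore $m^\flat(0)=0$ and $m^\flat(\lambda_j)=\lambda_j^{-1}$.
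\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Take $m$ as in Lemma \ref{lem:multiplier}. The heat and wave operators commute with the summation in \eqref{eq:cycle}, and by \eqref{eq:split} so does $m^\flat(\Box)$. Hence $\cG_\varphi$ is given by the series \eqref{eq:cycle} with $\cG_m$ in place of $\delta_Z$.

The form $\cG_m$ decays faster than every exponential of the distance to $Z$. The number of translates of $Z$ which occur in the series within a given distance of a point grows at most exponentially. So the series converges absolutely and uniformly on the compact diagonal cycle. Only regular $\gamma$ contribute there, and their stabilizers are trivial. Unfolding gives the absolutely convergent sum
\begin{equation}\label{eq:unfold}
\hgt_{w_0}(\varphi)=\sum_{\gamma}\Int_m(\gamma)\prod_{w\mid\infty,\ w\neq w_0}\Theta_w(\gamma)\prod_{w\nmid\infty}\Orb(\gamma,\varphi_w),
\end{equation}
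taken over the regular double cosets in $\mathrm H(E^+)\backslash\mathrm G(E^+)/\mathrm H(E^+)$.

Consider an orbit $g$ in $\partial J_{w_0}(f')$. It matches a unique regular rational orbit for a unique hermitian space $W'$ over $E$ of dimension $n$ \cite[\S2]{zh12}. If $\prod_{w\neq w_0}\Orb(g,f'_w)\neq0$, then $W'_w\cong W_w$ for all $w\neq w_0$. By the product formula for discriminants, $W'$ then has signature $(n-p,p)$ at $w_0$ with $p$ odd.

If $p\geq3$, the term vanishes by Theorem \ref{thm:A} (iii). If $p=1$, then $W'\cong W$ by the Hasse principle, so $g$ matches one of the double cosets in \eqref{eq:unfold}, and each of these arises from exactly one $g$. By Theorem \ref{thm:A} (ii) the term of $g$ is the negative of the corresponding term of \eqref{eq:unfold}. \qed

\end{document}
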